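\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Leb}{Leb}
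\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}

\title[Word equations in unitary matrices]{Word equations in unitary matrices: counting, $1$-bounded entropy, and $L^2$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $1$-bounded entropy $h$ of Jung and Hayes, which counts the matrix models of a tracial von Neumann algebra up to unitary conjugacy. We show that it takes every positive real value on $\mathrm{II}_1$ factors, settling the question of whether it can be finite and nonzero. Let $H\le\F_n$ be generated by $n$ words whose Fox Jacobian $J$ is injective on $\ell^2(\F_n)^n$. For every finitely generated tracial von Neumann algebra $P\supseteq L(H)$, we prove that
\[
h\bigl(L(\F_n)*_{L(H)}P\bigr)=h(P)+\log\det J,
\]
where $\det$ is the Fuglede--Kadison determinant. For example, the group $G=\langle a,b,t\mid[t,b],[t,a^2ba]\rangle$ satisfies $h(L(G))=\frac12\log\frac43$. For a class of groups containing this one, $h(L(G))$ is minus the $L^2$-torsion of $G$, so the von Neumann algebra determines the torsion within this class. We also obtain infinitely many hyperbolic groups whose factors are pairwise nonisomorphic and have trivial fundamental group.

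The formula comes from a count of approximate solutions of $n$ word equations in $n$ unitary $N\times N$ matrices. For every asymptotically free right-hand side, the number of macroscopically distinct asymptotically free solutions grows like $(\det J)^{N^2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how many essentially different matrix models a tracial von Neumann algebra $M$ can have. The growth rate of this number in $M_N(\C)$, on the exponential scale $N^2$ and up to unitary conjugacy, is the $1$-bounded entropy $h(M)$. Hayes~\cite{hayes} defined this invariant, building on Voiculescu's microstates~\cite{voiculescu-iii} and Jung's strong $1$-boundedness~\cite{jung}. We compute it for a class of amalgamated free products (Theorem~\ref{introthm:formula}). We thereby obtain group factors with $0<h(M)<\infty$ (Theorem~\ref{introthm:examples}), and for a class of groups we identify the value with an $L^2$-torsion (Corollary~\ref{introcor:torsion}).

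The invariant has so far been used as a dichotomy. It is $+\infty$ for free group factors, and it is at most $0$ for factors that have a Cartan subalgebra, have property Gamma, or are not prime~\cite{hayes}. This dichotomy underlies Hayes's approach to the Peterson--Thom conjecture~\cite{hayes-pt}. It also separates $L(\F_2)$, up to elementary equivalence, from the non-Gamma factor of Chifan, Ioana, and Kunnawalkam Elayavalli~\cite{cike}, whose commutation theorem Davis recently strengthened~\cite{davis}.

For some algebras, only a finite upper bound is known. Jung~\cite{jung-rank} and Shlyakhtenko~\cite{shlyakhtenko} obtained such bounds for finitely presented sofic groups with vanishing first $L^2$-Betti number; see also~\cite{hjk-cohomology}. Hayes, Jekel, and Kunnawalkam Elayavalli~\cite{hjk-t} obtained them for factors with property~(T). It has been an open question whether any algebra satisfies $0<h(M)<\infty$; see~\cite{hjk-t}. The recently announced isomorphism of the free group factors~\cite{openai} shows that the first $L^2$-Betti number of a group is not an invariant of its von Neumann algebra. Our results show that microstates nevertheless give a real-valued invariant, and that it detects the secondary $L^2$-invariant.

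\subsection*{The entropy formula}
Let $F=\F_n$ have basis $a_1,\ldots,a_n$. The Fox derivatives $\partial_j:\Z F\to\Z F$ are the additive maps determined by $\partial_ja_i=\delta_{ij}$ and $\partial_j(gg')=\partial_jg+g\,\partial_jg'$ for $g,g'\in F$. For $w=(w_1,\ldots,w_n)\in F^n$, let
\[
J=(\partial_jw_i)_{i,j=1}^n\in M_n(\Z F)\subseteq M_n(L(F)),
\]
and let $\mu$ be the spectral distribution of $\abs J$ with respect to $\Tr\otimes\tau$, a measure of mass $n$. We call $w$ \emph{nondegenerate} if $J$ is injective on $\ell^2(F)^n$, and we then set
\[
D(w):=\log\det J=\int\log t\,d\mu(t).
\]
This number is finite and nonnegative, and the words $w_i$ freely generate a subgroup $H\le F$ (Lemma~\ref{lem:jacobian}). Hence any $n$ free Haar unitaries $y_1,\ldots,y_n$ in a tracial von Neumann algebra $P$ give an embedding $L(H)\subseteq P$, by $w_i\mapsto y_i$.

\begin{introthm}[Theorem~\ref{thm:formula}]
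\label{introthm:formula}
Let $w$ be nondegenerate, and let $P$ be a finitely generated tracial von Neumann algebra containing $L(H)$. Then
\[
h\bigl(L(F)*_{L(H)}P\bigr)=h(P)+D(w).
\]
\end{introthm}

Thus adjoining to $P$ a solution of the equations $w_i(x)=y_i$ increases the entropy by the logarithm of the determinant of their Jacobian.

\subsection*{Finite positive entropy and \texorpdfstring{$L^2$}{L2}-torsion}
In $\F_2=\langle a,b\rangle$, the pair $w=(a^2ba,b)$ has $D(w)=\frac12\log\frac43$. This one computation gives the following examples.

\begin{introthm}[Theorem~\ref{thm:examples}]
\label{introthm:examples}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $G=\langle a,b,t\mid[t,b],[t,a^2ba]\rangle$, then $L(G)$ is a $\mathrm{II}_1$ factor with $h(L(G))=\frac12\log\frac43$. The same holds for a two-generator one-relator group.
\item Every number in $(0,\infty)$ is the $1$-bounded entropy of a separable $\mathrm{II}_1$ factor.
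\item There are torsion-free hyperbolic groups $G_1,G_2,\ldots$ with
\[
0<h(L(G_1))<h(L(G_2))<\cdots<\infty.
\]
The factors $L(G_k)$ are pairwise nonisomorphic and have trivial fundamental group.
\end{enumerate}
\end{introthm}

Let $\mathcal G$ be the smallest class of groups with the following two properties. It contains every residually finite group with infinite center and a finite classifying space. It contains $F*_H\Lambda$ whenever $\Lambda\in\mathcal G$, the tuple $w$ is nondegenerate, and $H$ is embedded in $\Lambda$. We write $\rho^{(2)}(G)$ for the $L^2$-torsion of $G$, with the sign convention of L\"uck~\cite{luck}.

\begin{introcor}[Corollary~\ref{cor:torsion}]
\label{introcor:torsion}
Every $G\in\mathcal G$ satisfies $h(L(G))=-\rho^{(2)}(G)$. In particular, two groups in $\mathcal G$ with isomorphic tracial von Neumann algebras have the same $L^2$-torsion.
\end{introcor}

The closest earlier results are the upper bounds in~\cite{jung-rank,shlyakhtenko,hjk-cohomology}. There, positivity of the determinant of a Fox Jacobian is used to show that $h$ is finite. Determinants and torsion also compute the dynamical entropy of algebraic actions, by work of Li and Thom~\cite{li-thom} and of Hayes~\cite{hayes-sofic}. In that setting the equations are linear.

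For the fundamental group of a finite-volume hyperbolic $3$-manifold, $-\rho^{(2)}$ is the volume divided by $6\pi$~\cite[Chapter~4]{luck}. We do not know whether $h(L(G))=-\rho^{(2)}(G)$ for these groups. Our argument requires the right-hand sides $y_i$ to be free, and it does not apply to them.

\subsection*{Counting matrix solutions}
Theorem~\ref{introthm:formula} rests on a statement about matrices. Let $Y_N\in U(N)^n$ converge in $^*$-distribution to free Haar unitaries. Given a neighborhood $\cO$ of this limiting distribution, let $S_N(\cO,\delta,\eps)$ be the largest size of an $\eps$-separated set of tuples $X\in U(N)^n$ with distribution in $\cO$ and $\norm{w(X)-Y_N}_2\le\delta$.

\begin{introthm}[Theorem~\ref{thm:count} with $P=L(H)$]
\label{introthm:count}
If $w$ is nondegenerate, then
\[
\sup_{\eps>0}\ \inf_{\cO,\delta}\ \limsup_{N\to\infty}\frac1{N^2}\log S_N(\cO,\delta,\eps)=D(w),
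\]
and the same holds with the lower limit.
\end{introthm}

The sequence $Y_N$ is arbitrary. For Theorem~\ref{introthm:examples}(i), we need tuples that almost commute with an asymptotically Haar unitary. Such tuples are extremely atypical, so an average over Haar-distributed $Y_N$ gives no information about them.

\subsection*{The method}
Our starting point is the method by which Davis~\cite{davis} makes moment identities exact in matrix models: one linearizes the equations at a free tuple and inverts the derivative there. In that work the equations are scalar, and the derivative has a bounded right inverse. Here there are $nN^2$ real equations in as many unknowns. The derivative is $J$, acting through conjugation, and its inverse is in general unbounded.

We replace the inverse by a matrix $A$ over $\R F$ for which $JA-1$ is small in $\ell^2$. We use $A$ to define a flow that approximately multiplies $w(X)$ by a prescribed free tuple $U$. There is no useful bound on the size of $A$. However, for every $A$, the flow preserves the free distribution exactly, and it distorts Haar measure near free tuples by a factor $e^{o(N^2)}$. It follows that the asymptotically free part of $w^{-1}(B)$ has about the same volume as $B$, for every small ball $B$ centered at an asymptotically free tuple. Each cluster of solutions accounts for a fraction $e^{-N^2D(w)}$ of this volume, and we obtain the count by division.

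Trace-preserving polynomial flows go back to Voiculescu~\cite{voiculescu-cyclomorphy}. To our knowledge, moving a word by such a flow is also the mechanism of~\cite{openai}. We claim no novelty for that idea, and we use no result of~\cite{openai}. Our upper bound for the volume of a cluster uses the iteration over scales of Jung~\cite{jung-rank}, in a form close to that of~\cite{hjk-cohomology}.

\subsection*{Organization}
Section~\ref{sec:preliminaries} contains the definitions and the results that we quote. We compute the total volume of the solutions in Section~\ref{sec:flows} and the volume of one cluster in Section~\ref{sec:local}. We prove Theorem~\ref{introthm:formula} in Section~\ref{sec:formula} and apply it to groups in Section~\ref{sec:groups}.

\subsection*{Conventions}
Inclusions of tracial von Neumann algebras are unital and trace-preserving. We write $\tr=N^{-1}\Tr$ on $M_N(\C)$, and the norms $\norm\cdot_1$ and $\norm\cdot_2$ use $\tr$. For a tuple, $\norm\xi_2^2=\sum_i\norm{\xi_i}_2^2$ and $\norm\xi_\infty=\max_i\norm{\xi_i}_\infty$. Products, adjoints, and functional calculus of tuples are taken entrywise. The imaginary unit is $\ii$, and $\Arg$ takes values in $(-\pi,\pi]$. A \emph{free tuple} is a tuple of freely independent Haar unitaries. A set is $\eps$-separated if distinct points have distance greater than $\eps$.

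\section{Microstates, volumes, and the Fox Jacobian}
\label{sec:preliminaries}

We recall the definition of $h$ and fix a normalization of volume. We then identify $J$ with the derivative of the word map.

\subsection{Definitions and quoted results}
On $U(N)^m$ we use the bi-invariant Riemannian distance
\[
d(X,Y)=\norm{\Arg(XY^*)}_2,\qquad
\norm{X-Y}_2\le d(X,Y)\le\frac\pi2\norm{X-Y}_2.
\]
The \emph{law} of an $m$-tuple $z$ of unitaries is the function $g\mapsto\tau(g(z))$ on $\F_m$. Laws carry the metrizable topology of pointwise convergence. For a set $\cO$ of laws, $\Gamma_N(\cO)$ is the set of tuples in $U(N)^m$ with law in $\cO$.

For $\Omega\subseteq U(N)^m$, let $K_\eps(\Omega)$ be the least size of a set $T\subseteq U(N)^m$ such that every tuple in $\Omega$ has a simultaneous unitary conjugate within distance $\eps$ of $T$. If $z$ generates a diffuse tracial von Neumann algebra $P$, set
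\[
h_\eps(z)=\inf_{\cO}\limsup_{N\to\infty}\frac1{N^2}\log K_\eps(\Gamma_N(\cO)),
\qquad h(P)=\sup_{\eps>0}h_\eps(z),
\]
where $\cO$ ranges over the neighborhoods of the law of $z$. The usual definition has bounded self-adjoint microstates. One passes between the two by taking real and imaginary parts and polar decompositions.

\begin{fact}[{\cite{hayes}, \cite[Sections~3 and~4]{hjk-t}}]
\label{fact:entropy}
The value $h(P)$ does not depend on the generators. It is nonnegative if $P$ is Connes embeddable and is $-\infty$ otherwise. If $P$ has diffuse center, then $h(P)\le0$. If $P$ is a $\mathrm{II}_1$ factor, then its amplifications satisfy $h(P^t)=t^{-2}h(P)$ for all $t>0$.
\end{fact}

From now on, sequences are indexed by an arbitrary infinite set of dimensions $N$. We say that nonempty sets $\Omega_N$ of matrix tuples \emph{converge to} a tuple $z$ if every sequence $Z_N\in\Omega_N$ converges to $z$ in $^*$-distribution. If $z$ is a free tuple, we call the sets, or the sequence, \emph{asymptotically free}. A limit that holds for every sequence $Z_N\in\Omega_N$ holds uniformly on $\Omega_N$, and we use this without comment.

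Let $\mathfrak h_N$ be the real Hilbert space of $n$-tuples of self-adjoint matrices, of dimension $nN^2$, and let $m_N$ be the Haar probability measure on $U(N)^n$. The map $\xi\mapsto e^{\ii\xi}$ is $1$-Lipschitz from $\norm\cdot_2$ to $d$. It is injective on $\{\norm\xi_\infty<\pi\}$, and the image of this set has full measure. For a suitable normalization $\Leb$ of Lebesgue measure, $m_N$ has density
\[
\varrho(\xi)=\prod_{i=1}^n\prod_{k<l}\left(\frac{\sin((\theta_{ik}-\theta_{il})/2)}{(\theta_{ik}-\theta_{il})/2}\right)^2
\]
in these coordinates, where $\theta_{ik}$ are the eigenvalues of $\xi_i$. Hence
\begin{equation}
\label{eq:density}
\varrho\le1,\qquad\text{and}\qquad \varrho(\xi)\ge e^{-nN^2r^2}\quad\text{if }\norm\xi_\infty\le r\le1.
\end{equation}
Let $V_N=\Leb\{\norm\xi_2\le1\}$, and set
\[
\vol_N(\Omega)=\frac1{N^2}\log\frac{m_N(\Omega)}{V_N}.
\]
By \eqref{eq:density}, a ball of radius $\delta$ has $\vol_N$ at most $n\log\delta$. Finally, set
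\[
Q_N=\{\xi\in\mathfrak h_N:\norm\xi_2\le1,\ \norm\xi_\infty\le3\}.
\]

\begin{fact}[{Voiculescu~\cite{voiculescu-limit,voiculescu-strengthened}}]
\label{fact:freeness}
We have $\Leb(Q_N)/V_N\to1$. Let $X_N$ be Haar distributed in $U(N)^n$, let $\xi_N$ be uniform in $Q_N$ and independent of $X_N$, and let deterministic unitary tuples $Z_N$ converge to $z$. Then $(X_N,\xi_N,Z_N)$ converges in $^*$-distribution, in probability, to $(x,s,z)$. Here $x$ is a free tuple, $s$ is a free semicircular family with $\norm s_2=1$, and $x,s,z$ are freely independent.
\end{fact}

Indeed, a uniform point of the unit ball of $\mathfrak h_N$ is a tuple of independent GUE matrices multiplied by a scalar tending to $n^{-1/2}$ in probability, and the norm of a GUE matrix tends to $2$. We use convergence in probability as follows: it provides Borel sets, of probability at least $1/2$ for large $N$, that converge to the limit in the sense above.

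We also need the standard description of a free product with $L(F)$ as a crossed product.

\begin{fact}
\label{fact:grading}
Let a free $n$-tuple $x$ be freely independent from a von Neumann subalgebra $B$. Then the algebras $B^g=g(x)Bg(x)^*$, $g\in F$, are freely independent. The von Neumann algebra $\cK$ that they generate is normalized by $x$, and the spaces $\cK g(x)$, $g\in F$, are mutually orthogonal. In particular, if $x_i'\in\cK x_i$ are unitaries, then $g(x')\in\cK g(x)$ for all $g\in F$, and $x'$ is a free tuple.
\end{fact}

\subsection{The derivative of the word map}
For $\alpha=\sum_g\alpha(g)g\in\R F$ and a unitary $n$-tuple $x$, let $\alpha_x=\sum_g\alpha(g)\Ad(g(x))$. For $A\in M_n(\R F)$ and a self-adjoint $n$-tuple $\xi$, set
\[
(A_x\xi)_i=\sum_j(A_{ij})_x\xi_j,\qquad \norm A_2^2=\sum_{i,j,g}A_{ij}(g)^2.
\]
For $X\in U(N)^n$, the map $A\mapsto A_X$ is a $^*$-representation on $\mathfrak h_N$. If a path of unitary tuples satisfies $\dot x=\ii\xi x$, then by the product rule,
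\begin{equation}
\label{eq:fox}
\frac d{dt}g(x)=\ii\Bigl(\sum_j(\partial_jg)_x\xi_j\Bigr)g(x),
\qquad
\frac d{dt}w(x)=\ii(J_x\xi)\,w(x).
\end{equation}

\begin{lemma}
\label{lem:jacobian}
Let $w$ be nondegenerate.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $\log t$ is $\mu$-integrable, and $D(w)\ge0$.
\item The words $w_1,\ldots,w_n$ freely generate a subgroup $H$.
\item The infimum of $\norm{JA-1}_2$ over $A\in M_n(\R F)$ is zero.
\item If $X_N$ is asymptotically free, then $N^{-2}\Tr f(\abs{J_{X_N}})\to\int f\,d\mu$ for every continuous $f:[0,\infty)\to\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a matrix over the integral group ring of a residually finite group, $\int_{(0,\infty)}\log t\,d\mu\ge0$ by L\"uck's theorem~\cite[Chapter~13]{luck}. Since $\mu$ has bounded support and no atom at zero, this gives~(i).

The group $H$ is free of some rank $r\le n$. By the chain rule for Fox derivatives, $J$ factors through $\ell^2(F)^r$, so $r=n$ by comparison of von Neumann dimensions. Free groups of finite rank are Hopfian, which proves~(ii).

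An injective element of the finite algebra $M_n(L(F))$ has dense range. We may therefore approximate each column of the identity matrix by $J$ applied to a finitely supported vector. Taking real parts of the coefficients gives~(iii).

The trace of $\Ad(g(X))$ on the self-adjoint matrices is $N^2\abs{\tr g(X)}^2$. Hence $N^{-2}\Tr A_{X_N}\to(\Tr\otimes\tau)(A)$ for every $A\in M_n(\R F)$. The operators $J_X$ are uniformly bounded, so (iv) follows by approximating $f(t)$ by polynomials in $t^2$.
\end{proof}

\emph{Standing assumptions.}
In Sections~\ref{sec:flows}--\ref{sec:formula}, $w$ is nondegenerate and $D=D(w)$. The algebra $P$ is generated by a finite unitary tuple $z$ whose first $n$ entries form a free tuple $y$. We identify $W^*(y)$ with $L(H)$, and we write $x$ for the canonical generators of $L(F)$ in
\[
M=L(F)*_{L(H)}P.
\]
Thus $w(x)=y$, and $(x,z)$ generates $M$. When $Z$ is a matrix tuple of the same length as $z$, we write $Y$ for its first $n$ entries.

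\section{Flows and the volume of the solution set}
\label{sec:flows}

We show that the word map neither creates nor loses volume near asymptotically free tuples, on the exponential scale $N^2$. The solutions that we construct are also in approximately free position over $L(H)$ with respect to any given model of $P$.

\begin{theorem}[Volume of the solution set]
\label{thm:volume}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\delta>0$ and $Y_N\in U(N)^n$. If $\Omega_N\subseteq U(N)^n$ are asymptotically free Borel sets on which $d(w(X),Y_N)\le\delta$, then
\[
\limsup_N\vol_N(\Omega_N)\le n\log\delta.
\]
\item For every neighborhood $\cO'$ of the law of $(x,z)$, there is $\delta_0>0$ with the following property. If $0<\delta<\delta_0$ and $Z_N$ converges to $z$, then there are asymptotically free Borel sets $\Omega_N\subseteq U(N)^n$ such that
\[
\liminf_N\vol_N(\Omega_N)\ge n\log\delta-5n\delta,
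\]
and, for large $N$, every $X\in\Omega_N$ satisfies $d(w(X),Y_N)\le\delta$ and $(X,Z_N)\in\Gamma_N(\cO')$.
\end{enumerate}
\end{theorem}

We give the proof after Lemma~\ref{lem:matrix-flow}. Fix $A\in M_n(\R F)$. For unitary $n$-tuples $x^0,u$ in a tracial von Neumann algebra, set $v=\Arg u$ and consider the equation
\begin{equation}
\label{eq:flow}
\dot x(t)=\ii\,(A_{x(t)}v)\,x(t),\qquad x(0)=x^0.
\end{equation}
If inverse letters are read as adjoints, the right side is a polynomial in $x(t)$, $x(t)^*$, and $v$, and $A_{x(t)}v$ is self-adjoint. The solution is therefore unitary, exists for all real $t$, and is real analytic in operator norm. We write $\Psi_u(x^0)=x(1)$.

Equation \eqref{eq:flow} can be solved in the universal $C^*$-algebra generated by $n$ unitaries and $n$ self-adjoint elements of norm at most $\pi$. Hence, for fixed $t$, the tuple $x(t)$ is an operator-norm limit of $^*$-polynomials in $(x^0,v)$, uniformly over all $x^0$ and $v$. In particular, the flow commutes with limits in $^*$-distribution of $(x^0,v)$, jointly with any other bounded tuple.

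\begin{lemma}
\label{lem:free-flow}
Suppose that $(x^0,u)$ is a free $2n$-tuple. Then $(x(t),u)$ is a free tuple for every $t$, and
\[
\norm{w(\Psi_u(x^0))-u\,w(x^0)}_2\le2\norm{JA-1}_2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the derivation of the algebraic free product $\C F*\C\langle v\rangle$ given by $\mathcal Dv_i=0$ and $\mathcal Da_i=\ii(A_av)_ia_i$, where $a=(a_1,\ldots,a_n)$. For $p$ in this algebra, the $k$th derivative of $\tau(p(x(t),v))$ at zero is $\tau((\mathcal D^kp)(x^0,v))$. By analyticity, the first assertion follows once we show that $\tau((\mathcal Dp)(x^0,v))=0$ for every $p$.

We evaluate at $(x^0,v)$, write $b^g=g(x^0)bg(x^0)^*$, and use Fact~\ref{fact:grading} with $B=W^*(v)$. It suffices to consider
\[
p=b_1^{g_1}\cdots b_l^{g_l}\,g_0(x^0),\qquad b_r\in\C\langle v\rangle,\quad g_r\in F.
\]
By \eqref{eq:fox}, we have $\mathcal Dg=\ii c(g)g$ and $\mathcal D(b^g)=\ii[c(g),b^g]$, where $c(g)$ is a finite real linear combination of the elements $v_j^k$ with $k\in F$. If $g_0\ne e$, then $\mathcal Dp\in\cK g_0(x^0)$ has trace zero.

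If $g_0=e$, then $\tau(\mathcal Dp)$ is a linear combination of terms indexed by triples $(g,k,j)$. Such a term is the derivative at $s=0$ of the trace obtained from $\tau(p)$ by conjugating all the factors with $g_r=g$ by $\exp(\ii sv_j^k)$. Let $B'$ be generated by the copies $B^{g'}$ with $g'\ne g$. The conjugating unitary lies in $B^g$ if $k=g$, and in $B'$ otherwise. In both cases, the conjugated copy of $B^g$ has the same distribution as before and is free from $B'$. The trace is thus independent of $s$, and $\tau(\mathcal Dp)=0$.

For the second assertion, \eqref{eq:fox} gives
\[
\frac d{dt}\bigl(e^{-\ii tv}w(x(t))\bigr)=\ii e^{-\ii tv}\bigl((JA-1)_{x(t)}v\bigr)w(x(t)).
\]
Each $v_j$ is uniformly distributed on $[-\pi,\pi]$. By the first assertion, the elements $g(x(t))v_jg(x(t))^*$ are orthogonal, with $L^2$-norm $\pi/\sqrt3<2$. Hence the derivative has $L^2$-norm at most $2\norm{JA-1}_2$. We conclude by integrating over $[0,1]$.
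\end{proof}

For $U\in U(N)^n$, the map $\Psi_U$ is a diffeomorphism of $U(N)^n$. We write $\Jac\Psi_U$ for its Jacobian with respect to $m_N$.

\begin{lemma}
\label{lem:matrix-flow}
If $(X_N,U_N)$ is an asymptotically free sequence of $2n$-tuples, then
\[
\limsup_Nd\bigl(w(\Psi_{U_N}(X_N)),U_Nw(X_N)\bigr)\le\pi\norm{JA-1}_2
\]
and $N^{-2}\log\Jac\Psi_{U_N}(X_N)\to0$.
\end{lemma}

\begin{proof}
The function $\Arg$ is bounded and is continuous off one point of the circle. Hence $(X_N,\Arg U_N)$ converges to the pair $(x^0,v)$ of Lemma~\ref{lem:free-flow}. That lemma gives the first assertion, and it shows that $X_N(t)$ is asymptotically free for every $t$.

By Liouville's formula, $\log\Jac\Psi_U(X)$ is the integral over $[0,1]$ of the divergence of \eqref{eq:flow} at $X(t)$. Right-invariant vector fields preserve Haar measure. Thus, with $V=\Arg U$, the divergence at $X$ is the trace on $\mathfrak h_N$ of
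\[
\zeta\longmapsto\frac d{ds}\Big|_{s=0}A_{e^{\ii s\zeta}X}V.
\]
By \eqref{eq:fox}, this trace is a fixed finite linear combination of traces of maps $\zeta\mapsto\ii[k(X)\zeta k(X)^*,b]$ on $M_N(\C)$, where $b=g(X)V_jg(X)^*$ and $g,k\in F$. Such a map has trace
\[
\ii N^2\bigl(\tr(k(X))\tr(k(X)^*b)-\tr(b\,k(X))\tr(k(X)^*)\bigr).
\]
This is zero when $k=e$, and its modulus is always at most $2\pi N^2\abs{\tr k(X)}$. For $k\ne e$, we have $\tr k(X_N(t))\to0$ for every $t$. The second assertion follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
\emph{The upper bound.}
Fix $\sigma>0$, and choose $A$ with $\pi\norm{JA-1}_2<\sigma$ by Lemma~\ref{lem:jacobian}(iii). By Fact~\ref{fact:freeness}, there are asymptotically free Borel sets $R_N\subseteq\Omega_N\times U(N)^n$ of measure at least $m_N(\Omega_N)/2$ for large $N$. By Lemma~\ref{lem:matrix-flow} and Fubini's theorem, the bijection $(X,U)\mapsto(\Psi_U(X),U)$ multiplies the measure of $R_N$ by $e^{o(N^2)}$. For large $N$, it maps $R_N$ into
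\[
\{(X',U):d(w(X'),UY_N)\le\delta+\sigma\}.
\]
Integrating first over $U$, we see that this set has the measure of a ball of radius $\delta+\sigma$. Thus $\limsup_N\vol_N(\Omega_N)\le n\log(\delta+\sigma)$, and we let $\sigma\to0$.

\emph{An approximate solution in a free product.}
Let $\mathcal N=W^*(x^0)*W^*(s)*P$, where $x^0$ is a free $n$-tuple and $s$ is the semicircular family of Fact~\ref{fact:freeness}. For $0<\delta<1/3$, choose $A$ with $\pi\norm{JA-1}_2<\delta^2$, and set
\[
\delta'=\delta-\delta^2,\qquad u=e^{\ii\delta's}\,y\,w(x^0)^*,\qquad x^\delta=\Psi_u(x^0).
\]
A Haar unitary that is free from an algebra remains so after multiplication on either side by unitaries of that algebra. Applying this to each $y_i$ in turn shows that $u$ is a free tuple, free from $W^*(x^0,s)$. By Lemma~\ref{lem:free-flow}, $x^\delta$ is a free tuple and $\norm{w(x^\delta)-y}_2\le\delta$.

We claim that the law of $(x^\delta,z)$ tends to that of $(x,z)$ as $\delta\to0$. The tuple $x^0$ is free from $B=W^*(s,u)$; let $\cK$ be as in Fact~\ref{fact:grading}. The vector field in \eqref{eq:flow} maps the closed subspace $\prod_i\cK x_i^0$ into itself. Hence $x_i^\delta\in\cK x_i^0$, and $g(x^\delta)\in\cK g(x^0)$ for every $g\in F$. Also $y_i\in\cK w_i(x^0)$, so every word in $y$ lies in $\cK g(x^0)$ for some $g\in H$. Therefore
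\[
E_{W^*(y)}(g(x^\delta))=0\qquad(g\in F\setminus H).
\]
Moreover, $x^\delta$ lies in $W^*(x^0,s,y)$, which is free from $P$ over $W^*(y)$. It follows that
\begin{equation}
\label{eq:reduced}
\tau\bigl(p_0\,g_1(x^\delta)\,p_1\cdots g_l(x^\delta)\,p_l\bigr)=0
\end{equation}
whenever $l\ge1$, $g_r\notin H$, $p_r\in P$, and $E_{W^*(y)}(p_r)=0$ for $0<r<l$. For any sequence of values of $\delta$ tending to zero, the tuples $x^\delta$ define a free tuple $x'$ in an ultrapower of $\mathcal N$. This tuple satisfies $w(x')=y$ and \eqref{eq:reduced}. Thus $W^*(x')$ and $P$ are free over $W^*(y)$, and $(x',z)$ has the law of $(x,z)$. This proves the claim.

We choose $\delta_0\le1/3$ so that the law of $(x^\delta,z)$ lies in the interior of $\cO'$ for $\delta<\delta_0$.

\emph{The lower bound.}
Fix $\delta<\delta_0$. Let $X$ be Haar distributed, let $\xi$ be uniform in $Q_N$ and independent of $X$, and set $U=e^{\ii\delta'\xi}Y_Nw(X)^*$. Then $d(Uw(X),Y_N)\le\delta'$. By \eqref{eq:density}, the pair $(X,U)$ has density at most $1/\beta_N$ with respect to $m_N\times m_N$, where
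\[
\beta_N=\Leb(Q_N)\,(\delta')^{nN^2}e^{-9n\delta^2N^2}.
\]
By Fact~\ref{fact:freeness}, there are Borel sets $R_N$ of such pairs, of probability at least $1/2$ for large $N$, on which $(X,U,Z_N)$ converges to $(x^0,u,z)$. They have Haar measure at least $\beta_N/2$. Choose $U_N$ so that the section $R_N'=\{X:(X,U_N)\in R_N\}$ has measure at least $\beta_N/2$, and set $\Omega_N=\Psi_{U_N}(R_N')$.

The sets $\Omega_N\times\{Z_N\}$ converge to $(x^\delta,z)$. Hence $\Omega_N$ is asymptotically free, and $\Omega_N\times\{Z_N\}\subseteq\Gamma_N(\cO')$ for large $N$. By Lemma~\ref{lem:matrix-flow}, we eventually have $d(w(X),Y_N)\le\delta^2+\delta'=\delta$ on $\Omega_N$, and
\[
\liminf_N\vol_N(\Omega_N)\ge n\log\delta'-9n\delta^2\ge n\log\delta-5n\delta.\qedhere
\]
\end{proof}

\section{Local volume and the number of solutions}
\label{sec:local}

In Theorem~\ref{thm:volume}, the determinant did not appear. It enters when we compute the volume of the solutions near a given one. Dividing the total volume by this local volume gives the following count.

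\begin{theorem}[Counting solutions]
\label{thm:count}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $\eps,\eta>0$, there are $\delta>0$ and a neighborhood $\cO_0$ of the law of $x$ such that, for all large $N$ and every $Y\in U(N)^n$, every $\eps$-separated subset of
\[
\{X\in\Gamma_N(\cO_0):d(w(X),Y)\le\delta\}
\]
has at most $e^{N^2(D+\eta)}$ elements.
\item For every $\eta>0$, there is $\eps>0$ with the following property. For every neighborhood $\cO'$ of the law of $(x,z)$, there is a neighborhood $\cO$ of the law of $z$ such that, for all large $N$ and every $Z\in\Gamma_N(\cO)$, the set
\[
\{X\in U(N)^n:(X,Z)\in\Gamma_N(\cO')\}
\]
has an $\eps$-separated subset with at least $e^{N^2(D-\eta)}$ elements.
\end{enumerate}
\end{theorem}

We prove the theorem after Lemma~\ref{lem:local-upper}. For the lower bound on the local volume, we perturb a solution by a regularized inverse of $\abs J$.

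\begin{lemma}
\label{lem:local-lower}
For every $\eta>0$, there is $C\ge1$ with the following property. Let $0<\delta<1/C$, and let $T_N\subseteq U(N)^n$ be asymptotically free finite sets. For large $N$, there are Borel sets $E(X)$, $X\in T_N$, whose unions are asymptotically free, such that
\[
\vol_N(E(X))\ge n\log\delta-D-\eta-C\delta^2,
\]
and every $X'\in E(X)$ satisfies
\[
d(X',X)\le C\delta,\qquad d(w(X'),w(X))\le\delta+C\delta^2.
\]
\end{lemma}

\begin{proof}
Let $L$ bound $\norm J$ and all the norms $\norm{J_X}$. By monotone convergence, $\frac12\int\log(t^2+\lambda)\,d\mu\to D$ as $\lambda\downarrow0$. Approximating $(t^2+\lambda)^{-1/2}$ from below for small $\lambda$, we find a real polynomial $p$ with
\[
p(t^2)>0,\quad t\,p(t^2)\le1\quad(0\le t\le L),
\qquad\int\log p(t^2)\,d\mu(t)>-D-\eta.
\]
Set $A=p(J^*J)$. Then $A_X$ is positive definite and $\norm{J_XA_X}\le1$. By Lemma~\ref{lem:jacobian}(iv), $N^{-2}\log\det A_X$ tends to the last integral, uniformly on $T_N$.

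By Fact~\ref{fact:freeness}, for large $N$ there are Borel sets $Q_N(X)\subseteq Q_N$ with $\Leb(Q_N(X))\ge V_N/4$, such that the pairs $(X,\xi)$ with $X\in T_N$ and $\xi\in Q_N(X)$ converge to a free tuple and a semicircular family free from it. Set
\[
E(X)=\{e^{\ii\delta A_X\xi}X:\xi\in Q_N(X)\}.
\]
The unions of these sets are asymptotically free by the last assertion of Fact~\ref{fact:grading}.

Since $A$ is finitely supported, $\norm{A_X\xi}_\infty$ is bounded on $Q_N$ by a constant depending only on $A$. This gives the bound on $d(X',X)$ and, with \eqref{eq:density}, the volume bound. By \eqref{eq:fox} and Taylor's formula,
\[
w(e^{\ii\delta A_X\xi}X)\,w(X)^*=e^{\ii\delta J_XA_X\xi}+O(\delta^2)
\]
in operator norm, uniformly in $N$, $X$, and $\xi$. As $\norm{J_XA_X\xi}_2\le1$, the remaining bound follows.
\end{proof}

For the upper bound, we must allow perturbations that are small only in $L^2$. The error in the linearization is then quadratic in $L^1$, and we remove a part of small rank to obtain an $L^2$ estimate. In the next lemma and in the proof of Lemma~\ref{lem:local-upper}, the constants $C$ and the meaning of ``sufficiently small'' depend only on $w$.

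\begin{lemma}
\label{lem:linearization}
For sufficiently small $\eps>0$ and every $N$, there is a finite set $\mathcal L\subseteq\mathfrak h_N$ with
\[
\log\abs{\mathcal L}\le CN^2\eps^{1/4}\log(1/\eps)
\]
and the following property. Let $X,X_0,Y\in U(N)^n$, and suppose that
\[
\xi=\Arg(XX_0^*),\qquad\zeta=\Arg(w(X)Y^*),\qquad\zeta_0=\Arg(w(X_0)Y^*)
\]
have $L^2$-norm at most $\eps$. Then, for some $\ell\in\mathcal L$,
\[
\norm{J_{X_0}\xi-\zeta+\zeta_0-\ell}_2\le C\eps^{7/4}.
\]
\end{lemma}

\begin{proof}
The second derivative of $t\mapsto w_i(e^{\ii t\xi}X_0)$ is a sum of boundedly many products, each containing two entries of $\xi$ and otherwise only unitaries. By H\"older's inequality and \eqref{eq:fox},
\[
\norm{w_i(X)w_i(X_0)^*-1-\ii(J_{X_0}\xi)_i}_1\le C\eps^2.
\]
We also have $w_i(X)w_i(X_0)^*=e^{\ii\zeta_i}e^{-\ii\zeta_{0,i}}$, which in the same way is within $C\eps^2$ of $1+\ii(\zeta_i-\zeta_{0,i})$ in $L^1$. Hence the self-adjoint tuple $R=J_{X_0}\xi-\zeta+\zeta_0$ satisfies $\norm{R_i}_1\le C\eps^2$ and $\norm{R_i}_2\le C\eps\le1$. At most $k=\lfloor\eps^{1/4}N\rfloor$ eigenvalues of $R_i$ have modulus greater than $C\eps^{7/4}$. Thus $R_i$ is within $C\eps^{7/4}$ of a self-adjoint matrix of rank at most $k$ and $L^2$-norm at most one.

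Such a matrix has the form $ST$, where $S$ is an $N\times k$ contraction and $T$ is a $k\times N$ matrix with $\Tr(T^*T)\le N$. Both $S$ and $T$ range over unit balls of normed spaces of real dimension $2kN$. These balls have $\eps^2$-nets of size at most $(3/\eps^2)^{2kN}$. We take $\mathcal L$ to consist of the $n$-tuples of real parts of products of net points.
\end{proof}

\begin{lemma}
\label{lem:local-upper}
For every $\eta>0$, there are $\eps>0$ and positive numbers $\delta_k\to0$ with the following property. Fix $k$, let $Y_N\in U(N)^n$, and let $\Omega_N$ be asymptotically free Borel sets on which $d(w(X),Y_N)\le\delta_k$. Then, for all large $N$ and every $X_0\in\Omega_N$,
\[
\vol_N\{X\in\Omega_N:d(X,X_0)\le\eps\}\le n\log\delta_k-D+\eta.
\]
\end{lemma}

\begin{proof}
First let $\Omega_N$ be asymptotically free Borel sets on which $d(w(X),Y_N)\le\delta$. Write $\Omega(X_0,\eps)$ for the set in the statement, and set
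\[
\kappa(\eps)=C\bigl(\eps^{1/4}+\mu([0,\eps^{1/8}])\bigr)\log(1/\eps).
\]
Suppose that $\eps$ is sufficiently small and $\delta\le\eps^{3/2}$. By Lemma~\ref{lem:linearization}, the coordinates $\xi=\Arg(XX_0^*)$ of the points of $\Omega(X_0,\eps)$ lie in the union of the sets
\[
\Xi_\ell=\{\xi\in\mathfrak h_N:\norm\xi_2\le\eps,\ \norm{J_{X_0}\xi+\zeta_0-\ell}_2\le\delta+C\eps^{7/4}\},\qquad\ell\in\mathcal L.
\]

\emph{Passing to a smaller radius.}
Let $\Pi$ be the spectral projection of $\abs{J_{X_0}}$ for $[0,\eps^{1/8}]$. By Lemma~\ref{lem:jacobian}(iv), its rank is at most $N^2(\mu([0,\eps^{1/8}])+\eps^{1/4})$ for large $N$. If $\xi,\xi'\in\Xi_\ell$, then $\norm{J_{X_0}(\xi-\xi')}_2\le3\eps^{3/2}$, and so
\[
\norm{(1-\Pi)(\xi-\xi')}_2\le3\eps^{11/8}.
\]
The ball of radius $\eps$ in the range of $\Pi$ is a union of at most $(5/\eps)^{\operatorname{rank}\Pi}$ sets of diameter at most $\eps^2$. We may assume that $3\eps^{11/8}+\eps^2\le\eps^{5/4}$. Hence, for large $N$, the set $\Omega(X_0,\eps)$ is covered by at most $e^{N^2\kappa(\eps)}$ sets $\Omega(X_1,\eps^{5/4})$ with $X_1\in\Omega_N$.

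\emph{The last radius.}
Suppose now that $\delta=\eps^{3/2}$. On $\Xi_\ell$ we have
\[
\norm{J_{X_0}\xi+\zeta_0-\ell}_2^2+\delta^2\norm\xi_2^2\le\delta^2(1+C\eps^{1/4})^2.
\]
Completing the square, we see that $\Xi_\ell$ lies in an ellipsoid of measure
\[
V_N\bigl(\delta(1+C\eps^{1/4})\bigr)^{nN^2}\det(J_{X_0}^*J_{X_0}+\delta^2)^{-1/2}.
\]
By Lemma~\ref{lem:jacobian}(iv),
\[
\frac1{2N^2}\log\det(J_{X_0}^*J_{X_0}+\delta^2)\longrightarrow\frac12\int\log(t^2+\delta^2)\,d\mu\ge D.
\]
Summing over $\ell$ and using $\varrho\le1$, we obtain, for large $N$,
\[
\vol_N(\Omega(X_0,\eps))\le n\log\delta-D+\kappa(\eps).
\]

\emph{Iteration.}
Set $\eps_j=\eps^{(5/4)^j}$ and $\delta_k=\eps_k^{3/2}$. With $\delta=\delta_k$, we apply the first step at the radii $\eps_0,\ldots,\eps_{k-1}$ and the second at $\eps_k$. For large $N$, this gives
\[
\vol_N(\Omega(X_0,\eps))\le n\log\delta_k-D+\sum_{j\ge0}\kappa(\eps_j).
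\]
The numbers $\log(1/\eps_j)$ grow geometrically with ratio $5/4$. For $0<t<1$, their sum over the indices with $t\le\eps_j^{1/8}$ is therefore at most $40\log(1/t)$. Since $\mu(\{0\})=0$,
\[
\sum_{j\ge0}\kappa(\eps_j)\le C\sum_{j\ge0}\eps_j^{1/4}\log(1/\eps_j)+40C\int_{(0,\eps^{1/8}]}\log(1/t)\,d\mu(t).
\]
By Lemma~\ref{lem:jacobian}(i), the right side tends to zero with $\eps$. We choose $\eps$ so that it is at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Suppose that (i) fails. Then, along a sequence of dimensions, there are tuples $Y_N$ and asymptotically free $\eps$-separated sets $T_N$ with
\[
\abs{T_N}>e^{N^2(D+\eta)},\qquad\max_{X\in T_N}d(w(X),Y_N)\longrightarrow0.
\]
We apply Lemma~\ref{lem:local-lower} with $\eta/2$. For small $\delta$, the sets $E(X)$ are disjoint. For large $N$, every $X'$ in their union satisfies $d(w(X'),Y_N)\le\delta+2C\delta^2$. By Theorem~\ref{thm:volume}(i),
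\[
n\log\delta+\eta/2-C\delta^2\le n\log(\delta+2C\delta^2),
\]
which is false for small $\delta$.

For (ii), choose $\eps$ and $(\delta_k)$ by Lemma~\ref{lem:local-upper} with $\eta/3$. If no neighborhood $\cO$ works for a given $\cO'$, then the conclusion fails along a sequence $Z_N$ converging to $z$. Choose $k$ so large that $5n\delta_k<\eta/3$ and Theorem~\ref{thm:volume}(ii) applies with $\delta=\delta_k$. Let $\Omega_N$ be the resulting sets, and let $T_N\subseteq\Omega_N$ be a maximal $\eps$-separated subset. The closed $\eps$-balls centered in $T_N$ cover $\Omega_N$. Hence
\[
\liminf_N\frac1{N^2}\log\abs{T_N}\ge(n\log\delta_k-\eta/3)-(n\log\delta_k-D+\eta/3)>D-\eta,
\]
contradicting the choice of $Z_N$.
\end{proof}

\section{The entropy of the amalgamated free product}
\label{sec:formula}

Theorem~\ref{thm:count} counts the models of $M$ above each model of $P$. To pass to conjugacy classes, we use the standard observation that few unitaries almost commute with a model of a Haar unitary.

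\begin{theorem}[The entropy formula]
\label{thm:formula}
Under the standing assumptions, $h(M)=h(P)+D$.
\end{theorem}

\begin{proof}
If $P$ is not Connes embeddable, then both sides are $-\infty$. We assume that it is.

\emph{The upper bound.}
Fix $\eps,\eta>0$, and choose $\delta\le\eps$ and $\cO_0$ by Theorem~\ref{thm:count}(i). Given a neighborhood $\cO$ of the law of $z$, choose a neighborhood $\cO'$ of the law of $(x,z)$ such that $(X,Z)\in\Gamma_N(\cO')$ implies
\[
X\in\Gamma_N(\cO_0),\qquad Z\in\Gamma_N(\cO),\qquad d(w(X),Y)\le\delta/2.
\]
After a simultaneous conjugation, $Z$ is within $\delta/2$ of one of $K_{\delta/2}(\Gamma_N(\cO))$ fixed tuples $Z'$. Then $d(w(X),Y')\le\delta$. For large $N$, the tuple $X$ is therefore within $\eps$ of one of at most $e^{N^2(D+\eta)}$ tuples depending only on $Z'$. Taking the infimum over $\cO$, we obtain
\[
h_{2\eps}(x,z)\le h_{\delta/2}(z)+D+\eta\le h(P)+D+\eta.
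\]
Thus $h(M)\le h(P)+D$.

\emph{The lower bound.}
Fix $\eta>0$, and choose $\eps$ by Theorem~\ref{thm:count}(ii). Let $0<\gamma<1$ satisfy $2\gamma^2+4\pi\sqrt n\,\gamma\le\eps$. Given $\cO'$, let $\cO$ be as in that theorem.

For $Z\in\Gamma_N(\cO)$, let $\mathcal E\subseteq M_N(\C)$ be the spectral subspace of $\Ad(Y_1)$ for the arc $\{\abs{\lambda-1}\le\gamma\}$, where $Y_1$ is the first entry of $Z$. This arc has Haar measure at most $\gamma/2$, and $y_1$ is a Haar unitary. After shrinking $\cO$, we may therefore assume that $\dim_\C\mathcal E\le\gamma N^2$. A unitary $u$ with $\norm{uY_1u^*-Y_1}_2\le\gamma^2$ is within $\gamma$ of the $L^2$ unit ball of $\mathcal E$. Hence these unitaries can be divided into at most $(3/\gamma)^{2\gamma N^2}$ classes of $L^2$-diameter at most $4\gamma$.

Choose a maximal set $\mathcal Z\subseteq\Gamma_N(\cO)$ whose conjugacy orbits are at mutual distance greater than $\gamma^2$. Then $\abs{\mathcal Z}\ge K_{\gamma^2}(\Gamma_N(\cO))$. For large $N$ and each $Z\in\mathcal Z$, let $T_Z$ be the $\eps$-separated set given by Theorem~\ref{thm:count}(ii). We bound the number of pairs $(X,Z)$, with $Z\in\mathcal Z$ and $X\in T_Z$, that have a conjugate within $\gamma^2/2$ of one fixed tuple.

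Let $(X_0,Z_0)$ be one such pair. For any other, there is a unitary $u$ with
\[
d\bigl((uX_0u^*,uZ_0u^*),(X,Z)\bigr)\le\gamma^2.
\]
Thus $Z=Z_0$, and $u$ lies in one of the classes above. If $X$ and $X'$ have unitaries in the same class, then
\[
d(X,X')\le2\gamma^2+\frac\pi2\sqrt n\cdot8\gamma\le\eps,
\]
so $X=X'$. The number of pairs is therefore at most $(3/\gamma)^{2\gamma N^2}$, and
\[
K_{\gamma^2/2}(\Gamma_N(\cO'))\ge K_{\gamma^2}(\Gamma_N(\cO))\,e^{N^2(D-\eta)}(3/\gamma)^{-2\gamma N^2}.
\]
Since $\cO'$ was arbitrary,
\[
h(M)\ge h_{\gamma^2}(z)+D-\eta-2\gamma\log(3/\gamma).
\]
Letting $\gamma\to0$ and then $\eta\to0$ completes the proof.
\end{proof}

In particular, the determinant is an invariant of the inclusion $L(H)\subseteq L(F)$, even when the rank of $F$ is allowed to vary.

\begin{corollary}
\label{cor:inclusion}
Let nondegenerate tuples $w$ and $w'$ generate $H\le\F_n$ and $H'\le\F_{n'}$. If a trace-preserving isomorphism $L(\F_n)\to L(\F_{n'})$ carries $L(H)$ onto $L(H')$, then $D(w)=D(w')$.
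\end{corollary}

\begin{proof}
Take $P=L(H)\mathbin{\overline\otimes}L(\Z)$. Then $h(P)=0$ by Fact~\ref{fact:entropy}, so $D(w)=h(M)$. The algebra $M$ depends only on the inclusion.
\end{proof}

\section{Group factors and \texorpdfstring{$L^2$}{L2}-torsion}
\label{sec:groups}

We now take $P=L(\Lambda)$, where $\Lambda$ is a finitely generated group containing a copy of $H$. Theorem~\ref{thm:formula} becomes
\begin{equation}
\label{eq:groups}
h\bigl(L(F*_H\Lambda)\bigr)=h(L(\Lambda))+D(w).
\end{equation}
We first compute one determinant and then compare \eqref{eq:groups} with the sum formula for $L^2$-torsion.

\subsection{Examples}
The determinant in the next lemma is known; see Haagerup and Larsen~\cite{haagerup-larsen} and Ben Aribi~\cite{ben-aribi}. We include the short calculation.

\begin{lemma}
\label{lem:determinant}
In $\F_2=\langle a,b\rangle$, the pair $w=(a^2ba,b)$ is nondegenerate, and $D(w)=\frac12\log\frac43$.
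\end{lemma}

\begin{proof}
With $T=1+a+a^2b$, we have
\[
J=\begin{pmatrix}T&a^2\\0&1\end{pmatrix}
=\begin{pmatrix}1&a^2\\0&1\end{pmatrix}\begin{pmatrix}T&0\\0&1\end{pmatrix}.
\]
The first factor is invertible with determinant one, so it suffices to consider the distribution $\nu$ of $\abs T$. Since $a$ and $a^2b$ form a basis of $\F_2$, the operator $\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ is the adjacency operator of the $3$-regular tree. For $s>0$, the resolvent recursion on this tree gives
\[
\int\frac s{s^2+t^2}\,d\nu(t)=\frac1{s+3q},\qquad\text{where }q>0\text{ and }q=\frac1{s+2q}.
\]
Thus $s=q^{-1}-2q$, and
\[
\frac12\int\log(s^2+t^2)\,d\nu(t)=-\log q-\frac12\log(1+q^2).
\]
Indeed, both sides have derivative $q/(1+q^2)$ in $s$, and both are $\log s+o(1)$ as $s\to\infty$. As $s\downarrow0$, we have $q\to2^{-1/2}$. Hence $\nu(\{0\})=0$ and $\int\log t\,d\nu=\frac12\log\frac43$.
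\end{proof}

\begin{lemma}
\label{lem:icc}
If $w$ is nondegenerate, $n\ge2$, and $H\ne F$, then every nontrivial conjugacy class of $F*_H\Lambda$ is infinite.
\end{lemma}

\begin{proof}
This is clear for elements of $F$. If $g\notin F$ has a finite conjugacy class, then a finite-index subgroup of $F$ commutes with $g$. This subgroup fixes the distinct vertices $F$ and $gF$ of the Bass--Serre tree, and hence an edge at $F$. Thus $H$ has finite index in $F$. Since both have rank $n\ge2$, Schreier's formula gives $H=F$.
\end{proof}

Let $\varphi$ be the injective endomorphism of $F=\F_2$ with $\varphi(a)=a^2ba$ and $\varphi(b)=b$. It is not surjective, since the exponent sum of $a$ is divisible by $3$ on its image. Given a finitely generated group $\Lambda$ and two elements $y_1,y_2\in\Lambda$ that freely generate a subgroup, set
\[
G_k(\Lambda)=F*_{\varphi^k(F)}\Lambda,\qquad\varphi^k(a)=y_1,\quad\varphi^k(b)=y_2.
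\]
Then $G_0(\Lambda)=\Lambda$ and $G_{k+1}(\Lambda)=F*_{\varphi(F)}G_k(\Lambda)$, where $\varphi(F)$ is identified with the copy of $F$ in $G_k(\Lambda)$. By \eqref{eq:groups} and Lemma~\ref{lem:determinant},
\begin{equation}
\label{eq:tower}
h\bigl(L(G_k(\Lambda))\bigr)=h(L(\Lambda))+\frac k2\log\frac43.
\end{equation}
By Lemma~\ref{lem:icc}, these algebras are $\mathrm{II}_1$ factors for $k\ge1$.

\begin{theorem}[Finite positive entropy]
\label{thm:examples}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The von Neumann algebras of the groups
\[
\langle a,b,t\mid[t,b],[t,a^2ba]\rangle,
\qquad
\langle a,c\mid c\,(a^2c^4a)\,c=(a^2c^4a)\,c\,(a^2c^4a)\rangle
\]
are $\mathrm{II}_1$ factors with $1$-bounded entropy $\frac12\log\frac43$.
\item Every number in $(0,\infty)$ is the $1$-bounded entropy of an amplification of either of these factors.
\item If $\Lambda$ is the fundamental group of a closed hyperbolic $3$-manifold, then $y_1,y_2\in\Lambda$ can be chosen so that every $G_k(\Lambda)$ is torsion-free and hyperbolic. The factors $L(G_k(\Lambda))$, $k\ge1$, have distinct entropies in $(0,\infty)$. They are pairwise nonisomorphic and have trivial fundamental group.
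\end{enumerate}
\end{theorem}

\begin{proof}
The first group in (i) is $G_1(\F_2\times\Z)$, with $y_1,y_2$ a basis of $\F_2$. The second is $G_1(B_3)$, where $B_3=\langle c,c'\mid cc'c=c'cc'\rangle$ is the braid group, $y_1=c'$, and $y_2=c^4$. These two elements are free. Indeed, their standard images $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right)$ in $\mathrm{SL}_2(\Z)$ are simultaneously conjugate to $\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, which are free by the ping-pong lemma. Both $\F_2\times\Z$ and $B_3$ are residually finite with infinite center, so their algebras have entropy zero by Fact~\ref{fact:entropy}. Now (i) follows from \eqref{eq:tower}, and (ii) from the amplification formula in Fact~\ref{fact:entropy}.

For (iii), we use three known results. By Kapovich~\cite[Theorem~C]{kapovich}, a nonelementary torsion-free hyperbolic group contains a malnormal quasiconvex free subgroup of rank two. Let $y_1,y_2$ be a basis of such a subgroup of $\Lambda$. An amalgam of two hyperbolic groups over a subgroup that is quasiconvex in both and malnormal in one is hyperbolic~\cite{bestvina-feighn,kharlampovich-myasnikov}. Hence $G_k(\Lambda)$ is hyperbolic, and it is torsion-free because $F$ and $\Lambda$ are. Finally, the algebra of an infinite finitely presented sofic group with vanishing first $L^2$-Betti number has $h<\infty$~\cite{shlyakhtenko,hjk-cohomology}. This applies to $\Lambda$, so $0\le h(L(\Lambda))<\infty$.

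By \eqref{eq:tower}, the entropies are distinct, finite, and positive. A factor $M$ with $0<h(M)<\infty$ satisfies $h(M^t)\ne h(M)$ for $t\ne1$, and so has trivial fundamental group.
\end{proof}

\subsection{Torsion}
Let $G$ have a finite classifying space. Suppose that the $L^2$-chain complex of its universal cover, with differentials $c_p$, is weakly acyclic and of determinant class. Then the $L^2$-torsion of $G$ is defined, and it is
\[
\rho^{(2)}(G)=-\sum_p(-1)^p\log\det c_p;
\]
see~\cite[Chapter~3]{luck}. For $G$ in the class $\mathcal G$ of the Introduction, we use the classifying spaces constructed in the following proof.

\begin{corollary}
\label{cor:torsion}
For every $G\in\mathcal G$, the $L^2$-torsion is defined, and
\[
h(L(G))=-\rho^{(2)}(G).
\]
\end{corollary}

\begin{proof}
First let $G$ be residually finite, with infinite center and a finite classifying space. Then $h(L(G))=0$ by Fact~\ref{fact:entropy}. By a theorem of Wegner~\cite[Theorem~3.113]{luck}, the $L^2$-torsion is defined and vanishes for a finite aspherical complex whose fundamental group is residually finite and has an infinite elementary amenable normal subgroup. Thus $\rho^{(2)}(G)=0$.

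Now suppose that the assertion holds for $\Lambda$, and let $G=F*_H\Lambda$. To a finite classifying space of $\Lambda$, attach $n$ loops $a_1,\ldots,a_n$ and then $n$ two-cells along the words $w_iy_i^{-1}$. The result is homotopy equivalent to the graph of spaces of the amalgam, so it is a finite classifying space of $G$. Its $L^2$-chain complex contains the complex induced from $\Lambda$. The quotient is concentrated in degrees $2$ and $1$, where it is the map $\ell^2(G)^n\to\ell^2(G)^n$ given by $J$.

Induction preserves weak acyclicity and determinants. In particular, this map is injective with dense range, and its logarithmic determinant is $D(w)$. By the sum formula~\cite[Theorem~3.35]{luck}, the torsion of $G$ is defined and
\[
\rho^{(2)}(G)=\rho^{(2)}(\Lambda)-D(w).
\]
Comparing with \eqref{eq:groups} proves the assertion for $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ben-aribi}
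F.~Ben Aribi, \emph{Fuglede--Kadison determinants over free groups and Lehmer's constants}, Confluentes Math. \textbf{14} (2022).

\bibitem{bestvina-feighn}
M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992), 85--101.

\bibitem{cike}
I.~Chifan, A.~Ioana, and S.~Kunnawalkam Elayavalli, \emph{An exotic $\mathrm{II}_1$ factor without property Gamma}, Geom. Funct. Anal. \textbf{33} (2023), 1243--1265.

\bibitem{davis}
E.~Davis, \emph{Finite-order independence: stability, lifting, and strong convergence}, preprint, 2026, arXiv:2611.41877.

\bibitem{haagerup-larsen}
U.~Haagerup and F.~Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras}, J. Funct. Anal. \textbf{176} (2000), 331--367.

\bibitem{hayes-sofic}
B.~Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. \textbf{26} (2016), 520--606.

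\bibitem{hayes}
B.~Hayes, \emph{$1$-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. IMRN (2018), no.~1, 57--137.

\bibitem{hayes-pt}
B.~Hayes, \emph{A random matrix approach to the Peterson--Thom conjecture}, Indiana Univ. Math. J. \textbf{71} (2022), 1243--1297.

\bibitem{hjk-t}
B.~Hayes, D.~Jekel, and S.~Kunnawalkam Elayavalli, \emph{Property (T) and strong $1$-boundedness for von Neumann algebras}, J. Inst. Math. Jussieu \textbf{24} (2025); arXiv:2107.03278.

\bibitem{hjk-cohomology}
B.~Hayes, D.~Jekel, and S.~Kunnawalkam Elayavalli, \emph{Vanishing first cohomology and strong $1$-boundedness for von Neumann algebras}, J. Noncommut. Geom. \textbf{18} (2024).

\bibitem{jung}
K.~Jung, \emph{Strongly $1$-bounded von Neumann algebras}, Geom. Funct. Anal. \textbf{17} (2007), 1180--1200.

\bibitem{jung-rank}
K.~Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, preprint, 2016, arXiv:1602.04726.

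\bibitem{kapovich}
I.~Kapovich, \emph{A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. \textbf{127} (1999), 461--486.

\bibitem{kharlampovich-myasnikov}
O.~Kharlampovich and A.~Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. \textbf{350} (1998), 571--613.

\bibitem{li-thom}
H.~Li and A.~Thom, \emph{Entropy, determinants, and $L^2$-torsion}, J. Amer. Math. Soc. \textbf{27} (2014), 239--292.

\bibitem{luck}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Ergeb. Math. Grenzgeb. (3), vol.~44, Springer, Berlin, 2002.

\bibitem{openai}
OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{shlyakhtenko}
D.~Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory \textbf{85} (2021), 217--228.

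\bibitem{voiculescu-limit}
D.~Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{voiculescu-iii}
D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.

\bibitem{voiculescu-strengthened}
D.~Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Internat. Math. Res. Notices (1998), no.~1, 41--63.

\bibitem{voiculescu-cyclomorphy}
D.~Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002), no.~6, 299--332.

\end{thebibliography}

\end{document}
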